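\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[$K$-trivial varieties over imperfect fields]
{Geometric normality of $K$-trivial varieties over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\red}{\operatorname{red}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
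\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\begin{document}

\begin{abstract}
We prove that a regular projective variety with numerically trivial canonical divisor
is geometrically normal over its field of constants once the characteristic exceeds
a bound depending only on the dimension.
Canonical singularities are allowed.
In particular, general fibres of Calabi--Yau fibrations are normal in large characteristic.
The result follows from an inequality for canonical divisors under Frobenius base change,
valid for all canonical varieties with pseudo-effective canonical divisor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fibrations with $K$-trivial fibres are basic objects in the classification of varieties,
the Iitaka fibration of a good minimal model being the main example.
In characteristic zero, their general fibres are no more singular than the total space.
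In characteristic $p>0$, every fibre can be non-normal, or non-reduced, even though the total space is smooth.
The generic fibre is then a regular variety over an imperfect field which is not geometrically normal.
In relative dimension one, Tate's genus change formula \cite{Tat52} confines this phenomenon to $p\leq 3$,
where it gives rise to quasi-elliptic fibrations \cite{BM76}.
Geometric singularities are expected to be mild for large $p$ in every dimension (cf.\ \cite{PW22}, \cite{WZ26}).

The aim of this article is to prove this expectation for normality.

\begin{thm}[Subsection \ref{ss-cons}]\label{intro-main}
For every positive integer $n$, there exists an integer $p_0(n)$ with the following property.
Let $k$ be a field of characteristic $p>p_0(n)$ and let $X$ be an $n$-dimensional projective variety over $k$
such that $H^0(X,\MO_X)=k$.
Assume that $X$ has canonical singularities (e.g.\ $X$ is regular) and that $K_X\equiv 0$.
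Then $X$ is geometrically normal over $k$.
\end{thm}

The bound is independent of $[k:k^p]$, of the Picard number, and of the degree of a polarisation.
Since $K$-trivial varieties of a given dimension are not bounded,
the theorem cannot be obtained by spreading out from characteristic zero.
The following results were known previously.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Patakfalvi and Waldron showed that if $X$ as above is not geometrically normal and $p>n+2$,
then $(X\times_k\overline k)^N_{\red}$ must be singular \cite[Theorem 1.4]{PW22}.
\item Wang and Zhang showed that regular surfaces with nef $-K_X$ are geometrically reduced for $p\geq 7$.
They found regular $K$-trivial surfaces which are not geometrically normal for $p=5,7$,
and asked whether geometric normality holds for large $p$ \cite[Question 1.1]{WZ26}.
Theorem \ref{intro-main} answers the $K$-trivial case of their question, in all dimensions.
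\item Baudin controlled the geometric singularities of $K$-trivial varieties
under hypotheses of quasi-$F$-splitting and existence of resolutions \cite{Bau26}.
\end{enumerate}
For the parallel problem on Fano varieties, see \cite{PW22}, \cite{BT22}, and \cite{JW21}.

Theorem \ref{intro-main} is a special case of a statement on canonical divisors.
Let $f:X_1:=(X\times_k k^{1/p})^N_{\red}\to X$ be the induced morphism.
By \cite{Tan18}, \cite{PW22}, \cite{Tan21}, and \cite{JW21}, we have
\[
K_{X_1}+(p-1)C\sim f^*K_X
\]
for an effective divisor $C$, which is zero exactly when $X$ is geometrically normal.
For a curve, this bounds $p$ because $\deg K_{X_1}\geq -2$.
In higher dimension, the missing ingredient is a lower bound for $K_{X_1}$.
We prove the following one.

\begin{thm}[cf.\ Theorem \ref{t-ineq}]\label{intro-ineq}
Fix a positive integer $n$ and a rational number $0<\delta<1$.
Then there exists an integer $p_0(n,\delta)$ with the following property.
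Let $k$ be a finitely generated field over a perfect field of characteristic $p>p_0(n,\delta)$.
Let $X$ be an $n$-dimensional projective variety over $k$ with canonical singularities
such that $H^0(X,\MO_X)=k$ and $K_X$ is pseudo-effective.
Then
\[
K_{X_1}+\delta(p-1)C
\]
is pseudo-effective.
\end{thm}

\begin{rem}
Theorem \ref{intro-ineq} fails for $\delta=0$, and Theorem \ref{intro-main} fails for normal Gorenstein surfaces,
in arbitrarily large characteristic (Section \ref{s-ex}).
Our proof uses a compactness argument and gives no explicit value of $p_0$.
It does not show that $X$ is smooth.
\end{rem}

\subsection{Applications}

Applied to generic fibres, Theorem \ref{intro-main} takes the following form.

\begin{cor}[Subsection \ref{ss-cons}]\label{intro-fib}
Let $\pi:V\to B$ be a projective morphism of varieties over an algebraically closed field of characteristic $p>0$
such that $\pi_*\MO_V=\MO_B$.
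Assume that $V$ has canonical singularities and that $K_V$ is numerically trivial on the generic fibre.
If $p>p_0(\dim V-\dim B)$, then general fibres of $\pi$ are normal.
\end{cor}

In the situation of Theorem \ref{intro-main}, the four invariants
$\gamma(X/k)$, $\ell_F(X/k)$, $m_F(X/k)$, and $\epsilon(X/k)$ of \cite{Tan21} all vanish.
For the last two, minimality is not needed.

\begin{thm}[Subsection \ref{ss-cons}]\label{intro-red}
Let $k$ be a field of characteristic $p>p_0(n)$ and
let $X$ be an $n$-dimensional projective variety over $k$ with canonical singularities such that $H^0(X,\MO_X)=k$.
Assume that $K_X$ has numerical dimension zero, i.e.\ $K_X$ is pseudo-effective and,
for every divisor $D$, the sequence $h^0(X,lK_X+D)$, $l\geq 1$, is bounded.
Then $X$ is geometrically reduced over $k$.
\end{thm}

\subsection{Strategy of the proof}

Set $Y:=(X\times_k\overline k)^N_{\red}$.
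If Theorem \ref{intro-ineq} fails, then there is a big divisor $M$ on $X$
whose Seshadri constant at a very general point is of bounded size, but which is divisible by $p$ on $Y$.
We rule this out in two stages.
\begin{enumerate}
\renewcommand{\labelenumi}{(\Roman{enumi})}
\item The volume of $M$ need not be bounded.
However, $X$ has a rational fibration whose fibres have bounded degree,
and $M$ is arbitrarily positive in the transverse directions (Section \ref{s-fib}).
The key point is that this fibration is defined over $k$ and is separable.
Its generic fibre therefore has a smooth model $W$ with $K_W$ pseudo-effective, although $K_Y$ may be very negative.
\item Write $M=mL$ on $Y$.
Rounding up a small multiple of the moving part of $M$ gives a big integral divisor $Q$ on $W$.
Using traces of Frobenius, we show that adding $K_Y$ and a small multiple of $M$ on $Y$
increases the restricted linear systems by $K_W+Q$.
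Iteration contradicts the degree bound in (I) (Section \ref{s-div}).
\end{enumerate}

Several ideas are borrowed.
Differentiation in the parameter direction is due to Ein--K\"uchle--Lazarsfeld \cite{EKL95}.
In characteristic zero, small Seshadri constants were related to fibrations in \cite{Nak03} and \cite{HK03},
and the base loci we use appear in \cite{AI20}.
Section \ref{s-jet} adapts the method of Musta\c{t}\u{a}--Schwede \cite{MS14}.
Stage (II) is modelled on effective birationality in characteristic zero
(\cite{HM06}, \cite{Tak06}, \cite{Tsu06}, and especially \cite{Bir23}).
Its iteration imitates the proof of invariance of plurigenera \cite{Siu98}, \cite{Pau07},
and its use of Castelnuovo--Mumford regularity follows \cite{Kee08} and \cite{Sch14}.
We use neither resolution of singularities nor the minimal model program in positive characteristic.

\section{Preliminaries}

This section fixes terminology and collects the facts we need on base changes and on bounded families.

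\subsection{Notation}\label{ss-notation}

\begin{enumerate}
\item We follow \cite{Tan21} for varieties over a field, and \cite[Definition 2.8]{Kol13} for canonical singularities.
The normalisation is denoted by $(-)^N$.
A {\em function field} is a finitely generated field over a perfect field of characteristic $p>0$.
The letter $q$ always denotes a power $p^e$.
\item A {\em divisor} on a normal variety $Z$ is an integral Weil divisor, not necessarily $\Q$-Cartier.
We regard $H^0(Z,D)$ as a subspace of $K(Z)$.
\item Let $Z$ be normal and projective.
A $\Q$-divisor is {\em big} if it is $\Q$-linearly equivalent to the sum of an ample and an effective $\Q$-divisor.
It is {\em pseudo-effective} if adding any ample $\Q$-divisor makes it big.
We write $D\preceq D'$ if $D'-D$ is pseudo-effective.
If $D$ is big and $D'$ ranges over a finite set of $\Q$-divisors,
then every integral divisor of the form $rD+D'$ with $r\gg0$ has a nonzero section.
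\item For a nonzero finite-dimensional subspace $V\subset K(Z)$,
let $\Pol(V)$ be the smallest divisor $G$ such that $V\subset H^0(Z,G)$.
The associated linear system has no fixed component.
We say that $V\subset H^0(Z,G)$ is {\em free} if $G$ is Cartier and $V$ generates $\MO_Z(G)$.
In this case $G=\Pol(V)$, and $\bigoplus_{l\geq0}H^0(Z,lG)$ is a finitely generated $\Sym V$-module.
\end{enumerate}

\subsection{Base changes}\label{ss-bc}

Unless otherwise stated, $k$ is a function field and
$X$ is a normal projective variety over $k$ of dimension $n\geq1$ with $H^0(X,\MO_X)=k$.
Set
\[
X_1:=(X\times_k k^{1/p})^N_{\red},\qquad Y:=(X\times_k\overline k)^N_{\red}.
\]
Divisors and their pullbacks along $Y\to X_1\to X$ \cite[Definition 2.15]{Tan21} are denoted by the same letters.
A $\Q$-divisor on $X$ is big if and only if it is big on $Y$.
Indeed, the sections on $Y$ are spanned by sections defined over $k^{1/p^\infty}$,
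and a suitable $p^e$-th power of such a section is a section on $X$.
The same equivalence follows for pseudo-effectivity.

\begin{thm}\label{t-JW}
There is an effective divisor $C$ on $X_1$ with $K_{X_1}+(p-1)C\sim K_X$ such that the following hold.
\begin{enumerate}
\item $C=0$ if and only if $X$ is geometrically normal.
\item If $X$ is not geometrically reduced, then $H^0(X_1,C)$ contains a non-constant function.
\item $K_Y\preceq K_X-(p-1)C$.
\end{enumerate}
\end{thm}

\begin{proof}
The existence of $C$, (1), and (2) are \cite[Theorem 1.1]{JW21} combined with \cite[Proposition 2.10]{Tan21}.
For (3), apply \cite[Lemma 2.9 and Theorem 3.16]{Tan21} to $X_1$.
\end{proof}

Since $K(X_1)^p\subset K(X)$, the ramification indices of $X_1\to X$ divide $p$.
Hence there is an effective divisor $R$ on $X$ whose pullback is
\[
R=pC.
\]

\begin{lem}\label{l-psef}
Assume that $X$ has canonical singularities and $K_X$ is pseudo-effective.
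Let $k\subset\kappa\subset K(X)$ be an intermediate field and
let $W$ be a smooth projective $\kappa$-variety with function field $K(X)$.
Then $K_W$ is pseudo-effective.
\end{lem}

\begin{proof}
Take a normal projective variety $X'$ with a birational morphism to $X$ and a morphism to a model of $\kappa$,
such that the generic fibre $X'_\kappa$ has a birational morphism to $W$.
As $X$ is canonical, $K_{X'}$ is pseudo-effective.
Restrict it to $X'_\kappa$ and push it forward to $W$.
\end{proof}

\subsection{Bounded families}\label{ss-bdd}

In Sections \ref{s-fib} and \ref{s-div}, we work with a sequence of varieties whose characteristics tend to infinity.
Fix a non-principal ultrafilter on the set of indices.
The index is suppressed, and an assertion is understood to hold for a set of indices belonging to the ultrafilter.
A {\em constant} is a number independent of the index.
A quantity is {\em bounded} if its absolute value is at most some constant.
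Thus a bounded integer is a constant, and an unbounded positive quantity exceeds every constant.

The ultraproduct $\kappa^*$ of a sequence of fields $\kappa$ has characteristic zero.
We use the following two facts.
\begin{enumerate}
\renewcommand{\labelenumi}{(S\arabic{enumi})}
\item A projective variety $W^*$ over $\kappa^*$ is defined by finitely many equations,
so it spreads out to a sequence of varieties $W$ over the fields $\kappa$.
The same holds for morphisms, curves, and divisors.
We call such sequences {\em standard}.
Spreading out preserves smoothness, geometric integrality, birationality, simple normal crossings,
(very) ampleness, linear and numerical equivalence, and intersection numbers.
\item Conversely, geometrically integral subvarieties of bounded degree in a projective space of bounded dimension
form a standard sequence, as they belong to a family of finite type over $\mathbb Z$ \cite[Corollaire 6.11]{Kle71}.
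\end{enumerate}
In particular, Hironaka's theorem over $\kappa^*$ gives standard resolutions and log resolutions of standard objects.

\begin{lem}\label{l-psef-limit}
Let $W$ be a standard smooth projective variety over algebraically closed fields.
If $K_W$ is pseudo-effective, then so is $K_{W^*}$.
\end{lem}

\begin{proof}
Set $d:=\dim W$.
If $K_{W^*}$ is not pseudo-effective, then by \cite[Theorem 2.2]{BDPP13}
there are a birational morphism $\mu$ from a smooth projective variety to $W^*$ and very ample divisors $A_i$ on its source
such that $\mu^*K_{W^*}\cdot A_1\cdots A_{d-1}<0$.
This inequality spreads out, which is a contradiction.
\end{proof}

\section{Frobenius traces and jets}\label{s-jet}

In this section, we turn asymptotic positivity at a generic point into sections of a given divisor.
The characteristic is arbitrary here.

\subsection{Two lemmas on surjectivity}

Let $Z$ be a normal projective variety over an $F$-finite field $k_Z=H^0(Z,\MO_Z)$,
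and let $k'$ be an $F$-finite separable extension of $k_Z$.
Then $Z_{k'}:=Z\times_{k_Z}k'$ is a normal variety \cite[Corollary 2.8]{Tan21}.
Let $(\MO,\m)$ be its local ring at a closed point lying over the generic point of $Z$.
This is a regular local ring and a localisation of $K(Z)\otimes_{k_Z}k'$.
For a divisor $D$ on $Z$, set
\[
S(D):=H^0(Z,D)\otimes_{k_Z}k'\subset\MO.
\]
Every nonzero element of $H^0(Z,D)$ is a unit of $\MO$.
Fix a big divisor $M$ on $Z$.
Any finite subset of $\MO$ lies in $S(rM)$ for some $r$ after multiplication by a common unit.
In particular, $S(rM)\to\MO/\m$ is surjective for $r\gg0$.

\begin{lem}\label{l-trace}
Let $\fa$ be an $\m$-primary ideal and let $c\in\Q_{\geq0}$.
Assume that for every $q\gg0$, the map $S(r_qM)\to\MO/\fa^{[q]}$ is surjective for some $r_q\leq cq+O(1)$.
If $D$ is a divisor such that $D-K_Z-cM$ is big, then $S(D)\to\MO/\fa$ is surjective.
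\end{lem}

\begin{proof}
The trace of Frobenius on $Z_{k'}$ gives a surjective $q^{-1}$-linear map $T^e:\MO\to\MO$
which sends $S(K_Z+q(D-K_Z))$ into $S(D)$ and $\fa^{[q]}$ into $\fa$.
For $q\gg0$, the divisor $K_Z+q(D-K_Z)-r_qM$ has a nonzero section on $Z$, which is a unit of $\MO$.
Hence $S(K_Z+q(D-K_Z))\to\MO/\fa^{[q]}$ is surjective.
Applying $T^e$, we obtain the assertion.
\end{proof}

\begin{lem}\label{l-filt}
Take $z_i\in S(r_iM)\cap\m$ for $1\leq i\leq h$, and let $\fc$ be the radical of $(z_1,\dots,z_h)$.
Then there is an integer $r_0$ with the following property.
If $\fd$ is an ideal such that $S(rM)\to\MO/(\fc+\fd)$ is surjective, then
\[
S(r'M)\to\MO/((z_1^{a_1},\dots,z_h^{a_h})+\fd)
\]
is surjective for all positive integers $a_i$ and all $r'\geq r+\sum a_ir_i+r_0$.
\end{lem}

\begin{proof}
The module $\MO/(z_1,\dots,z_h)$ has a finite filtration with cyclic quotients killed by $\fc$.
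We may choose generators $e_j$ of these quotients in $S(r_0'M)$ for some $r_0'$.
Then the target of our map has a filtration with cyclic quotients killed by $\fc+\fd$,
generated by the elements $z_1^{\mu_1}\cdots z_h^{\mu_h}e_j$ with $0\leq\mu_i<a_i$.
For $r_0\gg r_0'$, each of them lies in $S((r'-r)M)$ up to a unit.
Multiplying by $S(rM)$, we obtain every element of the corresponding quotient.
\end{proof}

\subsection{Base loci at a generic point}\label{ss-generic}

We return to the notation of Subsection \ref{ss-bc}.
Fix an algebraically closed field $\Omega\supset\overline k$ of infinite transcendence degree,
and set $Y_\Omega:=Y\times_{\overline k}\Omega$.
A point $y\in X(\Omega)$ is {\em generic} if it lies over the generic point of $X$.
Such a point identifies $K(X)$ with a subfield $k(y)\subset\Omega$.
The morphism $Y_\Omega\to(X\times_k\Omega)_{\red}$ is an isomorphism around $y$,
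and we also regard $y$ as a smooth point of $Y_\Omega$.
All generic points are conjugate under $\operatorname{Aut}(\Omega/k)$.

\begin{dfn}\label{d-sesh}
Let $M$ be a big divisor on $X$ and let $\lambda\in\Q_{>0}$.
Let $B_y(M,\lambda)$ be the germ at $y$ of the common zero set of
all $s\in H^0(Y_\Omega,rM)$, $r\geq1$, which vanish at $y$ to order at least $\lambda r$.
We define the {\em Seshadri constant} by
\[
\sigma(M):=\sup\{\lambda\mid\dim B_y(M,\lambda)=0\}.
\]
It is independent of $y$, and we have $0<\sigma(M)<\infty$ and $\sigma(rM)=r\sigma(M)$.
\end{dfn}

To obtain sections on $X$ rather than on $Y$, we need another local ring.
A {\em coordinate system} is a tuple $x=(x_1,\dots,x_n)$ in $K(X)$
which is a separating transcendence basis of $K(Y)$ over $\overline k$.
It exists because $K(X)$ generates $K(Y)$ over $\overline k$.
Let $k'$ be the separable closure of $k(x)$ in $K(X)$, and let
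\[
\MO_x:=(K(X)\otimes_k k')_{\m},\qquad \m:=\operatorname{Ker}(K(X)\otimes_k k'\to K(X)).
\]
This ring has the following properties, whether or not $X$ is geometrically reduced.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item It is the local ring of $X_{k'}$ at a closed point over the generic point of $X$.
\item Via the first factor, it is the local ring of a smooth $K(X)$-variety at a rational point,
with parameters $z_i:=1\otimes x_i-x_i\otimes1$.
The $K(X)$-linear derivations $\partial_i:=1\otimes\partial/\partial x_i$ are dual to the $dz_i$ and preserve each $S(D)$.
\item The embedding $k'\subset k(y)\subset\Omega$ induces a local homomorphism $\MO_x\to\MO_{Y_\Omega,y}$
which sends the $z_i$ to a regular system of parameters.
Hence it is flat and preserves orders of vanishing.
\item $B_y(M,\lambda)$ is the inverse image of the closed subset $B_x(M,\lambda)\subset\operatorname{Spec}\MO_x$
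defined by the elements of $S(rM)$, $r\geq1$, of order at least $\lambda r$.
\end{enumerate}
To see (d), note that $y$ is rational over the perfect closure of $k'$.
Hence the spaces of sections in Definition \ref{d-sesh} have bases defined over this perfect field.
A suitable $p^e$-th power of each basis element lies in $S(p^erM)$.

\begin{lem}\label{l-jet}
Let $(Z,\MO)$ be either $(X,\MO_x)$ or $(Y,\MO_{Y_\Omega,y})$.
Assume $\sigma(M)>\lambda$, and let $N\geq1$.
If $D$ is a divisor on $Z$ such that $D-K_Z-\frac{n(N+n)}{\lambda}M$ is big,
then $S(D)\to\MO/\m^N$ is surjective.
\end{lem}

\begin{proof}
Taking general linear combinations of powers of sections,
we find $r$ and a system of parameters $s_1,\dots,s_n\in S(rM)$ of order at least $\lambda r$.
For $a:=\lceil(N+n)q/(\lambda r)\rceil$, we have $s_i^a\in\m^{(N+n)q}\subset(\m^N)^{[q]}$.
Apply Lemma \ref{l-filt} with $\fd=0$, and then Lemma \ref{l-trace}.
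\end{proof}

\begin{prop}\label{p-start}
Assume that $\sigma(M)>4n(n+2)$ and $K_X\preceq\frac12M$.
Then the following hold.
\begin{enumerate}
\item $H^0(Y,K_Y+M)\neq0$, and $H^0(Y,D)\neq0$ for every divisor $D\succeq M$ on $Y$.
\item The ratios of elements of $H^0(X,(n+1)M)$ generate $K(X)$ over $k$.
\item Assume that $B_y(M,\lambda)$ has codimension at least $b$ for some $\lambda\geq4n(N+n)$.
Then the image of $S((n+1)M)$ in $\MO_x/\m^N$ has dimension at least $[K(X):k']\binom{N+b-1}{b}$ over $k'$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $K_Y\preceq K_X$, Lemma \ref{l-jet} implies (1).
It also shows that $S(M)\to\MO_x/\m^2$ is surjective.

Let us prove (2).
By this surjectivity, there are $s_0,\dots,s_n\in H^0(X,M)$ such that the $u_i:=s_i/s_0$ are algebraically independent over $k$.
The multiplication $K(X)\otimes_k k(u)\to K(X)$ defines a closed point of $X_{k(u)}$,
whose maximal ideal is generated by the $n$ elements $s_i\otimes1-s_0\otimes u_i$.
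Lemmas \ref{l-filt} and \ref{l-trace}, applied with $a_i=q$, $\fa=\m$, and $c=n$,
show that $H^0(X,(n+1)M)$ spans $K(X)$ over $k(u)$.
This implies (2).

Let us prove (3).
Choose $s_1,\dots,s_b\in S(rM)$ of order at least $\lambda r$ which generate an ideal of height $b$.
Complete them to a system of parameters by $s_{b+1},\dots,s_n\in S(M)\cap\m$.
Set $\fa:=\m^N+(s_{b+1},\dots,s_n)$.
We have $s_i^{a_i}\in\fa^{[q]}$, where $a_i:=\lceil(N+n)q/(\lambda r)\rceil$ for $i\leq b$ and $a_i:=q$ for $i>b$.
The same two lemmas, with $c=n+\frac14$, show that $S((n+1)M)\to\MO_x/\fa$ is surjective.
As $\MO_x/(s_{b+1},\dots,s_n)$ has dimension $b$, the length of $\MO_x/\fa$ is at least $\binom{N+b-1}{b}$.
\end{proof}

\section{Fibrations with bounded fibres}\label{s-fib}

In this section, we construct the fibration of stage (I).
We find its fibres in Subsection \ref{ss-fibre}, descend them in Subsection \ref{ss-descent},
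and bound their degrees in Subsection \ref{ss-degree}.

We use the conventions of Subsection \ref{ss-bdd}.
Consider a sequence $(k,X,M)$ with $n$ constant and $p\to\infty$, where $M$ is a big divisor on $X$.
Assume that
\[
1\leq\sigma(M)\leq c\qquad\text{and}\qquad K_X\preceq cM
\]
for a constant $c$.
For constants $\lambda$, the dimension of $B_y(M,\lambda)$ is a non-decreasing function of $\lambda$.
Let $d$ be its maximum and set $b:=n-d$.
Since $\sigma(M)$ is bounded, we have $d\geq1$.

Replacing $M$ by a constant multiple does not change $d$.
By Proposition \ref{p-start}, we may therefore assume the following.
\begin{enumerate}
\renewcommand{\labelenumi}{(M\arabic{enumi})}
\item $K_Y\preceq K_X\preceq M$, $H^0(Y,K_Y+M)\neq0$, and $H^0(Y,D)\neq0$ for every $D\succeq M$.
\item The ratios of elements of $H^0(X,M)$ generate $K(X)$ over $k$.
\item For every constant $N$ and every coordinate system $x$,
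the image of $S(M)$ in $\MO_x/\m^N$ has dimension at least $[K(X):k']\binom{N+b-1}{b}$ over $k'$.
\end{enumerate}
Fix a constant positive integer $\lambda$ with $\dim B_y(M,\lambda)=d$.
Let $U\subset H^0(Y_\Omega,M)$ be the $\Omega$-span of $H^0(X,M)$.
Assertions proved below for an arbitrary sequence of coordinate systems
hold for all coordinate systems simultaneously, since otherwise we could choose a sequence of exceptions.

\subsection{The fibres}\label{ss-fibre}

\begin{lem}\label{l-initial}
For every constant $N\geq1$, there exist $s_1,\dots,s_b\in S(M)\subset\MO_x$ of order $N$
whose initial forms are a regular sequence in $K(X)[z_1,\dots,z_n]$.
\end{lem}

\begin{proof}
Let $G_j\subset\m^j/\m^{j+1}$ be the $K(X)$-span of the image of $S(M)\cap\m^j$.
The derivations $\partial_i$ give $\partial G_j/\partial z_i\subset G_{j-1}$.
By (M3), we have $\sum_{j<N'}\dim G_j\geq\binom{N'+b-1}{b}$ for every constant $N'$.

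Pass to the ultraproduct $K^*$ of the fields $K(X)$.
The $G_j$ define a graded subspace $G^*\subset K^*[z]$ which is closed under differentiation.
Since $K^*$ has characteristic zero, the ring $K^*[\xi]$ of constant coefficient differential operators
pairs perfectly with $K^*[z]$ in each degree.
The orthogonal $I$ of $G^*$ is a homogeneous ideal, and $K^*[\xi]/I$ has Hilbert function $\dim G_j$.
Hence the zero set of $I$ has dimension at least $b$, and it contains $b$ linearly independent geometric points $\zeta$.

For such a point $\zeta$ and $h\in I_N$, we have $h(\partial)(\zeta\cdot z)^N=N!\,h(\zeta)=0$.
Thus $(\zeta\cdot z)^N$ lies in $G_N^*$ after extension of scalars.
Consequently the zero set of $G_N^*$, and hence that of $G_N$, has codimension at least $b$.
As $k'$ is infinite, $b$ general elements of $S(M)\cap\m^N$ have the required property.
\end{proof}

\begin{prop}\label{p-fibre}
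The following hold.
\begin{enumerate}
\item $B_x(M,\lambda)$ has exactly one component of dimension $d$, and its prime ideal $\p$ has regular quotient $\MO_x/\p$.
Hence $B_y(M,\lambda)$ has exactly one component of dimension $d$.
Its closure $F_y\subset Y_\Omega$ is smooth at $y$.
\item For every constant $N$, there exist $s_1,\dots,s_b\in U$, defined over $k(y)$,
which vanish along $F_y$ to order at least $N$ and whose common zero set has $F_y$ as an irreducible component.
\end{enumerate}
\end{prop}

\begin{proof}
The case $b=0$ is trivial.
Take a constant $N>\lambda$ and $s_1,\dots,s_b$ as in Lemma \ref{l-initial}.
These elements vanish on $B_x(M,\lambda)$.
The ring $A:=\MO_x/(s_1,\dots,s_b)$ has dimension $d$ and multiplicity $N^b$.
By the associativity formula,
\begin{equation}\label{e-assoc}
\sum_{\p}\length(A_\p)\,e(\MO_x/\p)\leq N^b,
\end{equation}
where $\p$ runs over the primes of the $d$-dimensional components of $B_x(M,\lambda)$.

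In particular, $e(\MO_x/\p)<p$.
Now $\MO_x/\p$ is the local ring of a $K(X)$-variety at a rational point,
so its multiplicity is unchanged by extending $K(X)$ to its algebraic closure.
If this variety were not geometrically reduced,
then its generic lengths after that extension would be divisible by $p$ (cf.\ \cite[Theorem 7.3]{Tan21}),
and so would its multiplicity.
Therefore $\MO_x/\p$ is generically smooth over $K(X)$.

It follows that the $\partial_i$ span the normal directions at the generic point of $\p$.
Thus an element of order $\nu<p$ along $\p$ has a derivative of order $\nu$ which is not in $\p$.
On the other hand, every derivative of $s_j$ of order at most $N-\lambda$ lies in $S(M)\cap\m^\lambda\subset\p$.
Hence $s_j$ has order at least $N-\lambda$ along $\p$, and $\length(A_\p)\geq(N-\lambda)^b$.

Choose $N$ such that $N^b<2(N-\lambda)^b$.
Then (\ref{e-assoc}) shows that $\p$ is unique and $e(\MO_x/\p)=1$.
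An excellent local domain of multiplicity one is regular \cite[Theorem 40.6]{Nag62}.
The remaining assertions of (1) follow from (c) and (d) in Subsection \ref{ss-generic}.
As $N$ can be any large constant, we have also proved (2).
\end{proof}

\subsection{Descent to the base field}\label{ss-descent}

Set $F:=F_y$.
We also write $F$ for its birational image in $X\times_k\Omega$, with the reduced structure.
Let $\kappa\subset\Omega$ be the smallest field of definition of this closed subscheme which contains $k$.

\begin{prop}\label{p-descent}
We have $\kappa\subset k(y)$, and $y$ is a generic point of $F$ over $\kappa$.
Thus $K(X)\simeq k(y)$ is the function field of a geometrically integral $\kappa$-variety $F_\kappa$ whose base change to $\Omega$ is $F$.
\end{prop}

\begin{proof}
Assume first that $b=0$.
It suffices to show that $X$ is geometrically reduced, for then $\kappa=k$.
By (M1) and Theorem \ref{t-JW}(3), we have $(p-1)C\preceq K_X-K_Y\preceq2M$.
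If $X$ is not geometrically reduced, then some nonzero section of $C$ on $Y_\Omega$ vanishes at $y$ by Theorem \ref{t-JW}(2).
Since $3M-(p-1)C$ is big, we obtain a nonzero section of $3rM$ of order at least $(p-1)r$ at $y$, for some $r>0$.
This contradicts $\dim B_y(M,\lambda)=n$.

Assume that $b\geq1$.
Since the construction of $F_y$ commutes with $\operatorname{Aut}(\Omega/k)$,
the variety $F_y$ is defined over the perfect closure of $k(y)$.
Let $y'\in F_y(\Omega)$ be a generic point over that field.
Then $y'$ is a generic point of $X$.

We claim that $F_{y'}=F_y$.
Take $s_1,\dots,s_b$ as in Proposition \ref{p-fibre}(2) with $N=\lambda$.
They vanish at $y'$ to order at least $\lambda$, so they vanish on $F_{y'}$.
Around $y'$, their common zero set is $F_y$.
Both varieties have dimension $d$, which proves the claim.
The field $k(y,y')$ has transcendence degree $d$ over $k(y')$,
so $y$ is a generic point of $F_{y'}$ over the perfect closure of $k(y')$.

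We next show that $k(y,y')$ is separable over $k(y')$.
Order a coordinate system $x$ so that $x_1,\dots,x_d$ give local parameters of $F_y$ at $y$.
The prime $\p$ of Proposition \ref{p-fibre} is the kernel of
\[
K(X)\otimes_k k'\to\Omega,\qquad g\otimes h\mapsto g(y')h(y).
\]
The ring $\MO_x/\p$ is smooth over the first factor, with parameters $z_1,\dots,z_d$.
Hence $x_n(y)$ is separable algebraic over $k(y')(x_1(y),\dots,x_d(y))$.
For any $g\in K(X)$, one of $(x_1,\dots,x_{n-1},g)$ and $(x_1,\dots,x_{n-1},x_n+g)$ is again a coordinate system.
As $d\leq n-1$, the same argument shows that $g(y)$ is separable algebraic over the same field.
This proves the separability.

Therefore the closure of $y$ over $k(y')$ is geometrically reduced, and its base change to $\Omega$ is $F_{y'}$.
In other words, $F=F_{y'}$ is defined over $k(y')$.
Hence $\kappa\subset k(y')$, and $y$ is generic on $F$ over $\kappa$.
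Since $y$ and $y'$ are conjugate, $F_y$ is also defined over $k(y)$.
\end{proof}

\subsection{Degrees of the fibres}\label{ss-degree}

Since $F$ dominates $Y$, every element of $K(Y)\otimes_{\overline k}\Omega$ is regular at the generic point of $F$.
Nonzero elements of $K(Y)$ have nonzero restrictions to $F$.
For a divisor $D$ on $Y$, set
\[
V(D):=H^0(Y_\Omega,D)|_F\subset K(F).
\]
We have $V(D)V(D')\subset V(D+D')$.
A section of $rM$ of order at least $\lambda r$ at $y$ vanishes on $F$, and hence
\[
\dim V(rM)\leq\binom{\lambda r+n}{n}.
\]
By (M2), the subspace $U|_F\subset V(M)$ defines a birational map on $F$.

\begin{prop}\label{p-linear}
There is a constant $c_1$ with the following property.
Let $W$ be a normal projective birational model of $F$ on which $U|_F$ is free, and set $P:=\Pol(U|_F)$.
Then
\[
\Pol(V(rM))\cdot P^{d-1}\leq c_1r\qquad\text{for all }r\geq1.
\]
\end{prop}

\begin{proof}
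Fix $r$, and let $\delta$ be the left hand side.
Take $s_1,\dots,s_b\in U$ whose common zero set has $F$ as a component.
Let $\Gamma\subset W$ be the integral curve cut out by $d-1$ generic members of $U|_F$, and let $y'$ be a generic point of $\Gamma$.
Here genericity is over a field of definition of all the preceding data.
Then $y'$ is a generic point of $X$, around which $W\simeq F$.
The ideal $\fc\subset\MO:=\MO_{Y_\Omega,y'}$ of $\Gamma$ is the radical of an ideal generated by $n-1$ elements of $U$.
Let $t\in\MO$ restrict to a parameter of $\Gamma$ at $y'$.

The curve $\Gamma$ avoids the base locus of $V(rM)\subset H^0(W,\Pol(V(rM)))$, which has codimension at least two.
So $V(rM)$ restricts to a free subspace of $H^0(\Gamma^N,G)$,
where $G$ is a divisor of degree $\delta$ whose support avoids $y'$.
Apply the finite generation in Subsection \ref{ss-notation}(4), and clear the denominators of the generators.
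We obtain an integer $r_0$ and a unit $\phi$ of $\MO/\fc$ such that
\[
\phi\,H^0(\Gamma^N,lG)\subset V((lr+r_0)M)|_\Gamma\qquad\text{for all }l\geq0.
\]

Let $j$ be a positive integer with $j<\delta/r$.
For $q\gg0$ and $l:=\lceil q/r\rceil$, the Riemann--Roch theorem shows that
$H^0(Y_\Omega,(lr+r_0)M)\to\MO/(\fc+(t^{jq}))$ is surjective.
Apply Lemma \ref{l-filt} with $a_i=q$ and $\fd=(t^{jq})$,
and then Lemma \ref{l-trace} with $\fa=\fc+(t^j)$ and $c=n$.
Since $K_Y\preceq M$, the map $H^0(Y_\Omega,(n+2)M)\to\MO/\fa$ is surjective.
It factors through $V((n+2)M)$, so $j\leq\dim V((n+2)M)$.
Thus we may take $c_1:=\binom{\lambda(n+2)+n}{n}+1$.
\end{proof}

\begin{cor}\label{c-model}
The following hold.
\begin{enumerate}
\item There is a standard smooth projective $\kappa$-variety $W_0$ with function field $K(X)$
on which the $\kappa$-span of $H^0(X,M)$ is free.
The corresponding divisor $P$ is linearly equivalent to a standard divisor which is nef and big on $W_0^*$.
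\item Let $W\to W_0\times_\kappa\Omega$ be a standard birational morphism from a smooth projective variety,
and let $A$ be a standard very ample divisor on $W$.
Then there is a constant $c_2$ such that $\Pol(V(rM))\cdot A^{d-1}\leq c_2r$ for all $r\geq1$.
\end{enumerate}
\end{cor}

\begin{proof}
The $\kappa$-span of $H^0(X,M)$ has bounded dimension $\dim U|_F$.
It maps $F_\kappa$ birationally onto a geometrically integral projective variety,
whose degree is at most $c_1$ by Proposition \ref{p-linear}.
This image is standard by (S2), and a standard resolution of it proves (1).

In (2), we have $lP\sim A+E$ for a constant $l$ and an effective divisor $E$.
The divisor $G:=\Pol(V(rM))$ moves without fixed components.
Hence $G\cdot E\cdot A^i\cdot P^{d-2-i}\geq0$ for $0\leq i\leq d-2$.
It follows that $G\cdot A^{d-1}\leq l^{d-1}G\cdot P^{d-1}\leq l^{d-1}c_1r$.
\end{proof}

\section{Divisibility after base change}\label{s-div}

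This section carries out stage (II). Its goal is the following theorem.

\begin{thm}\label{t-div}
Fix positive integers $n$ and $c$.
Then there exists an integer $m_0$ with the following property.
Let $k$, $X$, and $Y$ be as in Subsection \ref{ss-bc}, with $p>m_0$.
Assume that $X$ has canonical singularities and $K_X$ is pseudo-effective.
Let $M$ be a big divisor on $X$ such that $1\leq\sigma(M)\leq c$ and $K_X\preceq cM$.
If $M=mL$ on $Y$ for a positive integer $m$ and a divisor $L$ with $K_Y\preceq L$, then $m\leq m_0$.
\end{thm}

Suppose that the theorem fails.
Then there is a sequence of examples with $p\to\infty$ and $m\to\infty$.
We may replace $M$ by a constant multiple and use all the notation and results of Section \ref{s-fib}.
We reach a contradiction in Subsection \ref{ss-tower}.

\subsection{Rounding up on the fibre}

\begin{lem}\label{l-support}
On $W_0\times_\kappa\Omega$, the prime divisors whose coefficients in $P$ are not divisible by $m$ have bounded total degree.
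\end{lem}

\begin{proof}
Degrees are taken with respect to a standard very ample divisor.
For $r\geq m$, we have $V(rL)\neq0$ by (M1).
Set $P_r:=\Pol(V(rL))$, so that $\deg P_r\geq0$, $lP_r\leq P_{lr}$, and $P\leq P_m$.
Set $G:=P_{r_1}/r_1$ for $r_1:=(3m)!$.
Then $P_r\leq rG$ for $m\leq r\leq3m$, and $\deg G\leq c_2/m$ by Corollary \ref{c-model}(2).
Therefore the fractional parts satisfy
\begin{equation}\label{e-frac}
\deg\{rG\}\leq\deg(rG-P_r)\leq3c_2\qquad(m\leq r\leq3m).
\end{equation}
Moreover, $\lfloor mG\rfloor-P$ is effective of degree at most $c_2$.
So it suffices to prove the assertion for $\lfloor mG\rfloor$ instead of $P$.

Let $\rho$ be a coefficient of $G$ such that $m\nmid\lfloor m\rho\rfloor$, i.e.\ $\{\rho\}\geq1/m$.
We claim that
\[
\sum_{r=m}^{3m}\{r\rho\}\geq\frac m8.
\]
Write $\|\cdot\|$ for the distance to the nearest integer.
If $\|\rho\|<1/(4m)$, then $\{\rho\}>1-1/(4m)$, and every summand is at least $1/4$.
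Otherwise, $h:=\lceil1/(4\|\rho\|)\rceil$ satisfies $h\leq m$ and $\|h\rho\|\geq1/4$.
Then $\{r\rho\}+\{(r+h)\rho\}\geq1/4$ for every $r$, and summing over $m\leq r<2m$ proves the claim.
By (\ref{e-frac}), the total degree of the components with such coefficients is at most $72c_2$.
\end{proof}

By Lemma \ref{l-support} and (S2), there are a standard smooth projective variety $W$,
a standard birational morphism $W\to W_0\times_\kappa\Omega$,
and a standard simple normal crossing divisor $\Sigma=E_1+\dots+E_\nu$ on $W$, with $\nu\geq1$, such that the following holds:
all coefficients of the pullback of $P$ outside $\Sigma$ are divisible by $m$.
We denote this pullback again by $P$.
Fix a standard very ample divisor $A$ on $W$ and set $\deg G:=G\cdot A^{d-1}$.
The multiplicity of an effective divisor at any point is at most its degree.

By Lemma \ref{l-psef}, $K_{W_0}$ is pseudo-effective, and hence so is $K_W$.
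By Lemma \ref{l-psef-limit}, $K_{W^*}$ is pseudo-effective.
This is the only place in this section where we use that $X$ is canonical with pseudo-effective $K_X$.

Let $N$ be the largest integer $\leq m$ for which there exist $s_1,\dots,s_b\in U$
which vanish along $F$ to order at least $N$ and whose common zero set has $F$ as a component.
Fix such sections.
By Proposition \ref{p-fibre}(2), $N$ is unbounded.
Set
\[
\eta:=N^{-1/2},\qquad\gamma:=\frac{\eta}{2\nu}.
\]

\begin{lem}\label{l-round}
There is an integer $j\in[\eta m,2\eta m]$ such that the following hold for
\[
\beta:=j/m,\qquad Q:=\lceil\beta P\rceil,\qquad\Delta:=Q-\beta P.
\]
\begin{enumerate}
\item $\Delta$ is supported on $\Sigma$ and its coefficients are at most $1-\gamma$.
\item $Q$ is numerically equivalent to a standard $\Q$-divisor $Q_0$ such that $K_{W^*}+Q_0$ is big on $W^*$.
\end{enumerate}
\end{lem}

\begin{proof}
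For any integer $a$, the number of $j\in\{1,\dots,m\}$ with $0<\{ja/m\}<\gamma$ is at most $\gamma m$.
Indeed, $ja$ runs through the multiples of $g:=\gcd(a,m)$ modulo $m$, each $g$ times.
Applying this to the coefficients of $E_1,\dots,E_\nu$ in $P$, we exclude at most $\eta m/2$ values of $j$.
Since $\eta m\geq\sqrt m$ is unbounded, some $j\in[\eta m,2\eta m]$ remains, and it satisfies (1).

Let $H\sim P$ be a standard divisor, nef and big on $W^*$.
We have
\[
Q\sim_\Q\beta H+\sum_l\delta_lE_l,\qquad 0<\beta<1,\quad0\leq\delta_l<1.
\]
Choose finitely many curves spanning $N_1(W^*)_\Q$ and spread them out.
Their intersection numbers with $Q$ are bounded integers, hence constants.
Let $Q_0$ be the $\Q$-divisor $\beta H+\sum\delta_lE_l$ on $W^*$,
where the coefficients are those of one index at which these constant values are attained.
Then $Q_0$ is big, and hence so is $K_{W^*}+Q_0$.
For the other indices, $\beta H+\sum\delta_lE_l-Q_0$ is a combination of $H,E_1,\dots,E_\nu$ which is numerically trivial on $W^*$.
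Such combinations form a finite-dimensional space, and a basis of it remains numerically trivial on $W$.
Thus $Q\equiv Q_0$.
\end{proof}

\subsection{Extension from the fibre}

\begin{dfn}\label{d-dom}
Let $D$ be a divisor on $Y$ and let $G$ be a divisor on $W$.
We say that $D$ {\em dominates} $G$ if there are divisors $D_0$ on $Y$ and $G_0$ on $W$ such that
\[
H^0(W,lG-G_0)\subset V(lD+D_0)\qquad\text{for all }l\geq0.
\]
No boundedness is required of $D_0$ and $G_0$.
\end{dfn}

\begin{lem}\label{l-dom}
The following hold.
\begin{enumerate}
\item If $D$ dominates $G$ and $r\geq1$, then $rD$ dominates every divisor $G'\leq rG$.
\item If $V(D)$ contains a free subspace of $H^0(W,G)$, then $D$ dominates $G$.
\item If $D$ dominates an ample divisor $G$ and $rM-D$ is big, then $\deg G\leq c_2r$.
\end{enumerate}
\end{lem}

\begin{proof}
The assertion (1) is clear.
For (2), take finitely many generators $e_i\in H^0(W,l_iG)$ of $\bigoplus_lH^0(W,lG)$
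over the symmetric algebra of the free subspace.
Clearing denominators, we find $0\neq\phi\in K(F)$ and $D_0$ such that $\phi e_i\in V(l_iD+D_0)$ for all $i$.
Then $G_0:=\divi(\phi)$ works.

For (3), take $l\gg0$.
Then $lG-G_0$ is base point free, and $l(rM-D)-D_0$ has a nonzero section $\phi$ on $Y$.
Since $\phi H^0(W,lG-G_0)\subset V(lrM)$, Corollary \ref{c-model}(2) gives $\deg(lG-G_0)\leq c_2lr$.
Now let $l\to\infty$.
\end{proof}

We fix convenient canonical divisors.
By Proposition \ref{p-descent}, $K(Y)$ is the function field of $W_0$ over the composite field $\kappa\overline k$.
Let $\Lambda$ be the localisation of $\kappa\overline k\otimes_{\overline k}\Omega$ at the kernel of the multiplication map to $\Omega$.
It is a regular local ring of dimension $b$.
The local ring $(\MO_F,\m_F)$ of $Y_\Omega$ at the generic point of $F$
is also the local ring of $W_0\times_\kappa\Lambda$ at the generic point of the closed fibre.

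Choose separating transcendence bases $t'_1,\dots,t'_b$ of $\kappa\overline k/\overline k$ and $w_1,\dots,w_d$ of $K(X)/\kappa$.
The elements $t_i:=t'_i-t'_i(y)$ generate both the maximal ideal $\m_\Lambda$ and $\m_F$, and $(t,w)$ is a $p$-basis of $\MO_F$.
Set
\[
K_Y:=\divi(dt'_1\wedge\dots\wedge dt'_b\wedge dw_1\wedge\dots\wedge dw_d),\qquad
K_W:=\divi(dw_1\wedge\dots\wedge dw_d).
\]
With these choices, the trace $T_Y^e$ on $Y_\Omega$ sends $\sum t^\alpha w^{\alpha'}h_{\alpha\alpha'}^q$,
where all exponents lie in $[0,q-1]$, to the coefficient $h_{\alpha\alpha'}$ for which all exponents are $q-1$.
The trace $T_W^e$ has the same description in terms of $w$.
Consequently,
\begin{equation}\label{e-restr}
T_Y^e(\theta u)|_F=T_W^e((\tilde gu)|_F)
\quad\text{if}\quad\theta\equiv(t_1\cdots t_b)^{q-1}\tilde g\bmod\m_F^{[q]},
\end{equation}
for all $\theta,\tilde g,u\in\MO_F$.

\begin{prop}\label{p-ext}
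Assume that $D$ dominates $G$ and that $G-dA$ is ample.
Then $D+K_Y+jL$ dominates $G+K_W+Q$.
\end{prop}

\begin{proof}
Fix a closed point $v\in W$.
By Lemma \ref{l-dom}(2), it suffices to find an element of $V(D+K_Y+jL)\cap H^0(W,G+K_W+Q)$
which generates $\MO_W(G+K_W+Q)$ at $v$.
We work with a single member of the sequence and let $q\to\infty$.
In this proof, {\em fixed} means independent of $q$.
Take $D_0$ and $G_0$ as in Definition \ref{d-dom},
and take $s\in U$ whose restriction generates $\MO_W(P)$ at $v$.

\begin{step}\label{s1}
There is a fixed divisor $D_1$ on $Y$ with the following property.
For every $q$, there are an integer $0\leq a\leq nq/N$ and $\theta\in H^0(Y_\Omega,aM+D_1)$ such that
\[
\theta\equiv(t_1\cdots t_b)^{q-1}\tilde g\bmod\m_F^{[q]},\qquad0\neq g:=\tilde g|_F\in H^0(W,aP).
\]
\end{step}

If $b=0$, take $a=0$ and $\theta=1$.
Otherwise, let $\theta'$ be a monomial in $s_1,\dots,s_b$ of the largest degree $a$ such that $\theta'\notin\m_F^{[q]}$.
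Since $s_i\in\m_F^N$ and $\m_F^{bq}\subset\m_F^{[q]}$, we have $a\leq nq/N$.
Next, let $t^\mu$ be a monomial in $t_1,\dots,t_b$ of the largest degree such that $\theta:=t^\mu\theta'\notin\m_F^{[q]}$.
The ideal $(s_1,\dots,s_b)\MO_F$ contains a fixed power of $\m_F$, and it multiplies $\theta'$ into $\m_F^{[q]}$.
Hence $t^\mu$ belongs to a fixed finite set, and we may choose $D_1$ to bound the poles of its members.

We have $U\subset H^0(W_0,P)\otimes_\kappa\Lambda$.
So we can write $\theta=\sum e_l\lambda_l$, where $(e_l)$ is a $\kappa$-basis of $H^0(W_0,aP)$ and $\lambda_l\in\Lambda$.
The ring $\MO_F$ is flat over $\Lambda$, and the $e_l$ remain linearly independent over $\Omega$ modulo $\m_F$.
Hence the map
\[
H^0(W_0,aP)\otimes_\kappa\Lambda/\m_\Lambda^{[q]}\to\MO_F/\m_F^{[q]}
\]
is injective.
By maximality, $t_i\theta\in\m_F^{[q]}$ for all $i$.
Therefore each $\lambda_l$ lies in the socle of $\Lambda/\m_\Lambda^{[q]}$, which is spanned over $\Omega$ by $(t_1\cdots t_b)^{q-1}$.
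As $\theta\notin\m_F^{[q]}$, not all $\lambda_l$ vanish in this quotient.
This proves Step \ref{s1}.

\begin{step}\label{s2}
There are integers $r_q\geq a$ with $\beta q-r_q$ in a fixed finite set,
and nonzero functions $\psi\in K(Y)$ in a fixed finite set, such that
\[
T_W^e(\chi u)\in V(D+K_Y+jL)\qquad\text{for all }u\in H^0(W,qG-G_0),
\]
where $\chi:=g\cdot(\psi s^{r_q-a})|_F$ and $q\gg0$.
\end{step}

Set $r_q:=\lfloor\beta q\rfloor-r'$ for a fixed large integer $r'$.
Then $qj-r_qm$ takes finitely many values, all at least $r'm$.
Since $L$ is big, we can choose
\[
0\neq\psi\in H^0(Y,K_Y+(qj-r_qm)L-D_0-D_1)
\]
from a fixed finite set.
Since $\beta\geq N^{-1/2}>n/N$, we have $r_q\geq a$ for $q\gg0$.
Lift $u$ to $\tilde u\in H^0(Y_\Omega,qD+D_0)$.
Then
\[
\theta\psi s^{r_q-a}\tilde u\in H^0(Y_\Omega,K_Y+q(D+jL)).
\]
Its image under $T_Y^e$ lies in $H^0(Y_\Omega,K_Y+D+jL)$, and it restricts to $T_W^e(\chi u)$ by (\ref{e-restr}).
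This proves Step \ref{s2}.

\begin{step}\label{s3}
There is a fixed effective divisor $G_1$ such that, for $q\gg0$, the rule $u\mapsto T_W^e(\chi u)$ defines a homomorphism
\[
\Phi:(F_W^e)_*\MO_W(qG-G_0-G_1)\to\MO_W(G+K_W+Q)
\]
which is surjective at $v$. Here $F_W$ denotes the absolute Frobenius morphism.
\end{step}

Choose $G_1$ so that the finitely many $\Q$-divisors
\[
Z_0:=G_0+G_1+K_W+\divi(\psi|_F)+(\beta q-r_q)P
\]
are effective.
Set $Z_g:=\divi(g)+aP$ and $Z_s:=\divi(s|_F)+P$.
Both are effective, and $v\notin Z_s$.
Since $Q=\beta P+\Delta$, multiplication by $\chi$ embeds
$\MO_W(qG-G_0-G_1)$ into $\MO_W(K_W+q(G+Q))$ with zero divisor
\[
Z=q\Delta+Z_0+Z_g+(r_q-a)Z_s.
\]
Composing with the trace gives $\Phi$.

Around $v$, write $Z=\lfloor q\Delta\rfloor+Z'$.
The number $\deg P$ is bounded, whereas $\gamma N$ is unbounded.
Hence, for $q\gg0$,
\[
\operatorname{mult}_vZ'\leq\nu+\deg Z_0+\frac{nq}{N}\deg P\leq\gamma q-1.
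\]
Take local coordinates at $v$ adapted to $\Sigma$.
By Lemma \ref{l-round}(1), the local equation of $\lfloor q\Delta\rfloor$ is a monomial with all exponents at most $(1-\gamma)q$.
Thus the local equation of $Z$ contains a monomial with all exponents at most $q-1$, i.e.\ it is not in $\m_v^{[q]}$.
As in Fedder's criterion \cite{Fed83}, this means that $\Phi$ is surjective at $v$.
This proves Step \ref{s3}.

\medskip

For $1\leq i\leq d$, the divisor $G-iA$ is ample.
By Serre vanishing, $H^i(W,q(G-iA)-G_0-G_1)=0$ for $q\gg0$.
So the source of $\Phi$ is $0$-regular with respect to $A$, and hence globally generated.
By Step \ref{s3}, there is $u\in H^0(W,qG-G_0-G_1)$ such that $T_W^e(\chi u)$ generates $\MO_W(G+K_W+Q)$ at $v$.
By Step \ref{s2}, this element lies in $V(D+K_Y+jL)$.
\end{proof}

\subsection{Iteration}\label{ss-tower}

\begin{proof}[Proof of Theorem \ref{t-div}]
By Lemma \ref{l-round}(2), there are constant positive integers $h$ and $a_0$ and an effective divisor $E$ on $W$ such that
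\begin{itemize}
\item $h(K_W+Q)\equiv A+E$, and
\item $(a_0-d)A+i(K_W+Q)$ is ample for $0\leq i\leq h$.
\end{itemize}
By Lemma \ref{l-dom}(2), $M$ dominates $P$.
Since $P$ is linearly equivalent to a standard divisor which is big on $W^*$,
there is a constant $r_0$ such that $r_0M$ dominates a divisor linearly equivalent to $a_0A$.

We claim that for every constant $l\geq0$, the divisor
\[
D_l:=r_0M+lh(K_Y+jL)
\]
dominates a divisor $G_l\equiv(a_0+l)A$.
This holds for $l=0$.
If it holds for $l$, then we may apply Proposition \ref{p-ext} $h$ times,
and we find that $D_{l+1}$ dominates $G_l+h(K_W+Q)$.
By Lemma \ref{l-dom}(1), it dominates $G_{l+1}:=G_l+h(K_W+Q)-E\equiv(a_0+l+1)A$.
This proves the claim.

Since $j\leq2\eta m$ and both $1/\eta$ and $m$ are unbounded, we have $lh(j+1)\leq m$ for every constant $l$.
As $K_Y\preceq L$, it follows that $D_l\preceq(r_0+1)M$.
Lemma \ref{l-dom}(3) now gives
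\[
(a_0+l)A^d=\deg G_l\leq c_2(r_0+2).
\]
The right hand side is a constant independent of $l$, which is absurd.
\end{proof}

\section{Proofs of the main theorems}

In this section, we apply Theorem \ref{t-div} to a divisor close to the boundary of the big cone.
We then deduce the results stated in the introduction.

\subsection{The inequality for canonical divisors}

Recall that $R$ is the effective divisor on $X$ with $R=pC$.

\begin{thm}\label{t-ineq}
Fix $n$ and a rational number $0<\delta<1$.
Then there exists $p_0(n,\delta)$ with the following property.
Let $k$ and $X$ be as in Subsection \ref{ss-bc}, with $p>p_0(n,\delta)$.
If $X$ has canonical singularities and $K_X$ is pseudo-effective, then $K_X-(1-\delta)R$ is pseudo-effective.
\end{thm}

This implies Theorem \ref{intro-ineq}, because
\[
K_{X_1}+\delta(p-1)C\sim_\Q K_X-(1-\delta)R+(1-\delta)C.
\]

\begin{proof}
Assume that $p\geq8/\delta$ and that $K_X-(1-\delta)R$ is not pseudo-effective.
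We shall bound $p$ in terms of $n$ and $\delta$.
Fix an ample Cartier divisor $A$ on $X$.
For a large integer $N$, the divisor $H:=A+NK_X$ is big, whilst $H-(1-\delta)NR$ is not.
Let $a$ be the largest integer such that $pH-aR$ is big.
Then $0\leq a<(1-\delta)pN$.
Set
\[
M_0:=pH-aR\quad\text{on }X,\qquad L:=H-aC\quad\text{on }Y.
\]
Thus $M_0=pL$ is big and $M_0-R$ is not big.
From $pNK_X=M_0+aR-pA$, we obtain
\[
K_X\preceq\tfrac1pM_0+(1-\delta)R.
\]
By Theorem \ref{t-JW}(3), it follows that
\begin{equation}\label{e-KY}
K_Y\preceq K_X-\left(1-\tfrac1p\right)R\preceq L-\tfrac\delta2R.
\end{equation}

Set $\sigma:=\sigma(M_0)$ and $j:=\lfloor n(n+1)p/\sigma\rfloor+1$.
By Lemma \ref{l-jet}, we have $H^0(Y,K_Y+jL)\neq0$.
Together with (\ref{e-KY}), this gives
\begin{equation}\label{e-R}
\frac\delta2R\preceq\frac{j+1}{p}M_0,\qquad\text{where}\quad\frac{j+1}{p}\leq\frac{n(n+1)}{\sigma}+\frac2p.
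\end{equation}
Since $M_0-R$ is not big, we must have $(j+1)/p\geq\delta/2$.
Hence $\sigma\leq4n(n+1)/\delta$.

Set $M:=\lceil1/\sigma\rceil M_0$.
Then $1\leq\sigma(M)\leq1+4n(n+1)/\delta$.
By (\ref{e-R}), we also have
\[
K_X\preceq M_0+R\preceq\Bigl(1+\frac2\delta\bigl(n(n+1)+1\bigr)\Bigr)M.
\]
On $Y$, we have $M=mL$ with $m\geq p$, and $K_Y\preceq L$ by (\ref{e-KY}).
So Theorem \ref{t-div} applies with a value of $c$ depending only on $n$ and $\delta$.
It shows that $p\leq m_0$.
\end{proof}

\subsection{Geometric normality and geometric reducedness}\label{ss-cons}

Set $p_0(n):=p_0(n,1/2)$.
We first remove the restriction on the base field.

\begin{lem}\label{l-reduce}
It suffices to prove Theorems \ref{intro-main} and \ref{intro-red} when $k$ is finitely generated over $\F_p$.
\end{lem}

\begin{proof}
Write $X=X_0\times_{k_0}k$, where $k_0\subset k$ is finitely generated over $\F_p$ and $X_0$ is projective over $k_0$.
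By faithful flatness, $X_0$ is normal, $H^0(X_0,\MO_{X_0})=k_0$, and $K_{X_0}$ is $\Q$-Cartier.
The hypotheses on $K_X$ descend by flat base change, and the conclusions for $X$ and $X_0$ are equivalent.

It remains to check that $X_0$ is canonical.
Let $X_0'\to X_0$ be a proper birational morphism from a normal variety.
Then $X_0'\times_{k_0}k$ is integral, $S_2$, and Gorenstein in codimension one.
Let $X'$ be its normalisation.
The pullback of $K_{X_0'/X_0}$ to $X'$ is the sum of $K_{X'/X}$ and the conductor.
Both are effective, and hence so is $K_{X_0'/X_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-main}]
By Lemma \ref{l-reduce} and Theorem \ref{t-ineq}, we may assume that $K_X-\frac12R$ is pseudo-effective.
Since $K_X\equiv0$ and $R$ is effective, we get $R=0$.
The assertion follows from Theorem \ref{t-JW}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-fib}]
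The generic fibre of $\pi$ satisfies the hypotheses of Theorem \ref{intro-main} over $K(B)$, so it is geometrically normal.
The set of points of $B$ with geometrically normal fibre is constructible, hence it contains a non-empty open subset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-red}]
As above, we may assume that $k$ is a function field and $2K_X-R$ is pseudo-effective.
Choose a big divisor $M$ with $\sigma(M)>2n(n+1)$.
By Lemma \ref{l-jet}, we have $H^0(X,K_X+M+l(2K_X-R))\neq0$ for every $l\geq0$.
Suppose that $X$ is not geometrically reduced.
The $p$-th power of the function in Theorem \ref{t-JW}(2) is a non-constant element of $H^0(X,R)$.
Hence
\[
h^0(X,(2l+1)K_X+M)\geq h^0(X,lR)\geq l+1,
\]
which contradicts the assumption on the numerical dimension.
\end{proof}

\section{Examples}\label{s-ex}

We end with three elementary examples which show that the hypotheses are needed.

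\begin{ex}
Let $p\geq3$, and let $X$ be the regular projective model of $y^2=x^p+t$ over $\F_p(t)$.
Then $\deg K_X=p-3$, $X_1$ is a projective line, and $\deg C=1$.
So $K_{X_1}+\delta(p-1)C$ is pseudo-effective if and only if $\delta\geq2/(p-1)$.
Thus Theorem \ref{intro-ineq} fails for $\delta=0$, and its bound must depend on $\delta$.
\end{ex}

\begin{ex}
Let $3\leq p\leq n+2$ and $k:=\F_p(s_1,\dots,s_p)$.
The hypersurface $\{\sum s_ix_i^p=0\}\subset\mathbb P^{p-1}_k$ is regular, has trivial canonical divisor,
and is not geometrically reduced (\cite[Section 3]{Sch10}, \cite[Subsection 9.1]{Tan21}).
Its product with an abelian variety of dimension $n+2-p$ has the same properties.
Hence $p_0(n)$ must tend to infinity with $n$.
This lower bound is not sharp, since $p_0(2)\geq7$ by \cite{WZ26}.
\end{ex}

\begin{ex}
Let $p\geq5$ and $k:=\F_p(s,t)$.
The surface
\[
X:=\{sx^p+ty^p+z^p=0\}\subset\mathbb P_k(1,1,1,p-3)
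\]
is the cone over the regular plane curve with the same equation, polarised by its canonical divisor.
It is normal, $H^0(X,\MO_X)=k$, and $K_X\sim0$, but it is not geometrically reduced.
Hence the assumption on singularities in Theorem \ref{intro-main} cannot be dropped.
\end{ex}

\end{document}
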